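\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\GQ}{{{\mathcal G}_\Q}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\operatorname{H}}}
\newcommand{\ov}{\overline}
\newcommand{\isom}{\simeq}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
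\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[$x^2+y^3=z^n$]{Twists of $X(p)$ and the number of primitive solutions to $x^2+y^3=z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11D41; Secondary 11D45, 11G18, 11G50, 14G05}
\keywords{generalized Fermat equation, modular curve, Eisenstein ideal, descent, Vojta's inequality}

\begin{abstract}
Poonen, Schaefer and Stoll showed that $x^2+y^3=z^7$ has exactly $16$ primitive
integer solutions. We prove unconditionally that for every $n\ge7$ and all
nonzero integers $A,B,C$, the equation $Ax^2+By^3=Cz^n$ has at most
$(n\operatorname{rad}(ABC))^c$ primitive solutions, where $c$ is an absolute
constant. Solutions give rational points on twists of $X(p)$. Descent along the
Eisenstein ideal yields one Hecke eigenspace in which the Mordell--Weil rank is
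moderate, and we carry out Vojta's method inside that eigenspace.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $A,B,C$ be nonzero integers and let $n\ge7$. We study the integer solutions to
\begin{equation}\label{E:main}
 Ax^2+By^3=Cz^n
\end{equation}
with $\gcd(x,y,z)=1$, the {\em primitive} solutions. For $A=B=C=1$ and $n=7$ there
are $16$ of them, by the main theorem of Poonen, Schaefer and Stoll~\cite{PSS}.
We bound their number for all exponents and all coefficients.

\begin{theorem}\label{T:main}
There is an absolute constant $c$ with the following property. Let $R$ be the
product of the primes dividing $ABC$, and let $m$ be the least divisor of $n$
with $m\ge7$. Then \eqref{E:main} has at most $(mR)^c$ primitive solutions.
If $m>c$, it has at most $m^{65}R^{10}$.
\end{theorem}

In particular, $x^2+y^3=z^n$ has $O(n^{65})$ primitive solutions. We have not
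tried to optimize the exponents. What we really count is elliptic curves.

\begin{theorem}\label{T:curves}
There is an absolute constant $c$ with the following property. Let $m\ge7$, and
let $R\ge1$ be squarefree. The elliptic curves $E$ over $\Q$ for which $E[m]$ is
unramified at all primes not dividing $mR$ have at most $(mR)^c$ different
$j$-invariants. If $m>c$ is prime, they have at most $c\,m^{64}R^{10}$.
\end{theorem}

The Frey--Mazur conjecture predicts that for large $p$ the Galois module $E[p]$
determines $E$ up to isogeny. Theorem~\ref{T:curves} immediately gives an
unconditional substitute.

\begin{corollary}
Let $E_0$ be an elliptic curve over $\Q$ of conductor $N$, and let $p\ge7$ be
prime. The elliptic curves $E$ over $\Q$ with $E[p]\isom E_0[p]$ have at most
$(pN)^c$ different $j$-invariants.
\end{corollary}

The exponent of $m$ in Theorem~\ref{T:curves} does not grow with the number of
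primes dividing $R$. As a result, most equations in certain families have only
the obvious solutions.

\begin{corollary}\label{C:most}
Fix a set $S$ of $s$ primes, and let $p\ge7$ be prime. Of the $p^s$ integers
$C=\prod_{q\in S}q^{e_q}$ with $0\le e_q<p$, only $O_S(p^{64})$ are such that
$x^2+y^3=Cz^p$ has an integer solution with $\gcd(x,y)=1$ and $z\ne0$.
\end{corollary}

\subsection{Previous work on the signature $(2,3,n)$}

Darmon and Granville~\cite{DG} deduced from Faltings' theorem that
\eqref{E:main} has finitely many primitive solutions. For $A=B=C=1$, the
solutions are known for $n=7$ \cite{PSS}, $n=8$ \cite{Br03}, $n=9$ \cite{Br05},
$n=10$ \cite{Brown} and $n=15$ \cite{SS}, and classically when $6\mid n$. Freitas,
Naskr\c{e}cki and Stoll~\cite{FNS} found them for $n=11$ under the generalized
Riemann hypothesis, and reduced each prime exponent $p$ to at most ten twists of
$X(p)$. The exponent $25$ is studied in~\cite{FS}.

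For general $p$, the only bounds we know for the number of solutions come from
applying quantitative forms of Faltings' theorem to these twists, whose genus
$g$ is about $p^3/24$. Making the theorem of Dimitrov, Gao and
Habegger~\cite{DGH} explicit, Yu, Yuan and Zhou~\cite{YYZ} proved that a curve
whose Jacobian has rank $r$ has at most $10^{13}g^{8+3r/g}$ rational points.
This would be polynomial in $p$ if one knew that $r=O(g)$. The general bound for
$r$ is exponential in $g^2$ \cite[Proposition~5.1]{Rem}, and leads to a count
that is doubly exponential in a power of $p$.

It is conjectured that for $n\ge10$ the only primitive solutions to
$x^2+y^3=z^n$ with $xyz\ne0$ come from $3^2-2^3=1$. We do not prove this, nor a
bound independent of $n$. Our method counts solutions but does not bound their
size, so it does not produce lists like the one in~\cite{PSS}.

\subsection{The obstacles to uniformity in the exponent}

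There are three.

\subsubsection{The rank of the Jacobian is out of reach}
We do not try to bound it. A rational point on a twist of $X(p)$ gives a point of
$X_0(p)$ over an algebra $K$ of degree $p+1$, as is exploited in~\cite{FNS} for
$p=11$. Mazur's Eisenstein descent~\cite{Ma77}, performed over $K$, shows that
{\em some} Hecke eigenspace of $J_0(p)(K)\otimes\R$ has dimension $O(p)$ when $R$
is fixed. The trivial bound for the class number of $K$ suffices here, because
the index of the Eisenstein ideal has the order of magnitude of $p$.

\subsubsection{One eigenspace may be a tiny part of the Jacobian}
So we need inequalities of Mumford and Vojta type for the eigenspace itself. We
show that in it, most pairs of large points make an angle whose cosine is at
most $1.02/\sqrt p$ in absolute value. The auxiliary divisor is modelled on
Vojta's~\cite{Vo}. The use of Siegel's lemma, norms and Roth's lemma follows
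Bombieri~\cite{Bo}, and the use of canonical adelic metrics and spherical codes
follows~\cite{YYZ}. Heights on Hecke quotients of $J_0(p)$ were compared with the
height of $j$ earlier by Parent~\cite{Pa}.

\subsubsection{The error terms must be small}
The determinant method, in the form of~\cite{CCDN}, counts the points with
$h(j)\le p^3$, and gives no polynomial bound much beyond that. Hence error terms
that are merely polynomial in $p$ would not do. We use the action of
$\PSL_2(\F_p)$ to move the analysis to the $j$-line, and the resulting inequality
applies once $h(j)$ is large compared with $p^{5/2}\log p$.

\section{Notation}\label{S:notation}

Write $\GQ$ for the absolute Galois group of $\Q$, and $h$ for the absolute
logarithmic Weil height. From now on $p$ is a prime exceeding a sufficiently
large absolute constant $p_0$. Constants implied by $O$ and $\ll$ are absolute,
and $o(1)$ tends to $0$ as $p\to\infty$, uniformly in all other data.

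Fix a primitive $p$th root of unity $\zeta$. Let $X$ be the curve $X(p)$ over
$\Q(\zeta)$. Its noncuspidal points are pairs $(E,\phi)$, where
$\phi\colon\F_p^2\to E[p]$ sends the standard basis to a pair with Weil pairing
$\zeta$. The map $j\colon X\to\PP^1$ is Galois with group $G=\PSL_2(\F_p)$, of
order $D=p(p^2-1)/2$. For $x\in X(\Qbar)$, put $h(x)=h(j(x))$.

Let $J=J_0(p)$, and let $\iota\colon X_0(p)\to J$ be the embedding based at the
cusp $\infty$. For each line $a\in\PP^1(\F_p)$ in $\F_p^2$, define
\[
 \pi_a\colon X\to X_0(p),\quad (E,\phi)\mapsto(E,\phi(a)),\qquad
 P_a=\iota\circ\pi_a,\qquad j_a(E,\phi)=j(E/\phi(a)).
\]
The group $G$ permutes the $\pi_a$ faithfully and $2$-transitively. The $j_a$ are
the roots of the modular polynomial $\Phi_p(j,Y)\in\Z[j,Y]$, which is monic of
degree $p+1$ in each variable and has coefficients of size $\exp(O(p\log p))$
\cite{Co}.

Let $\T$ be the Hecke algebra of $J$. Its elements are fixed by the Rosati
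involution, and $\T\otimes\R=\prod_f\R$, where $f$ runs over the newforms of
weight $2$ on $\Gamma_0(p)$. Write $t_f$ for the components of
$t\in\T\otimes\R$, and $e_f$ for the idempotent belonging to $f$.

\section{Reduction to a single twist of $X(p)$}

Given a continuous homomorphism $\rho\colon\GQ\to\GL_2(\F_p)$, consider the
points $(E,\phi)\in X(\Qbar)$ such that $E$ is defined over $\Q$, has no complex
multiplication, and $\phi$ identifies $\rho$ with $E[p]$. These are rational
points on a twist of $X(p)$. Choose one such point for each $j$-invariant that
occurs, and call the resulting set $\Sigma(\rho)$.
Sections~\ref{S:descent}--\ref{S:large} prove the following.

\begin{theorem}\label{T:twist}
If $\rho$ is unramified at all primes not dividing $pR$, then
$\#\Sigma(\rho)\le p^{60}R^7$.
\end{theorem}

We first deduce the results of the introduction from it.

\subsection{Counting the twists}

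\begin{proof}[Proof of Theorem~\ref{T:curves}]
The least divisor $\ge7$ of an integer is prime or at most $36$. Replacing $m$ by
this divisor and $R$ by the radical of $mR$, we reduce to two cases.

\medskip\noindent{\em Case 1: $m=p>p_0$.}
By~\cite{Ma78}, $E[p]$ is irreducible. By Serre's conjecture~\cite{KW}, it arises
from a cuspidal eigenform of weight at most $p^2$ on $\Gamma_0(2^83^5R^2)$. The
dimensions of these spaces add up to $O(p^4R^3)$, which therefore bounds the
number of isomorphism classes of $E[p]$. An isomorphism class consists of at most
two $\SL_2(\F_p)$-conjugacy classes of homomorphisms $\rho$, and
$j(\Sigma(\rho))$ depends only on the latter class. There are $13$ rational CM
$j$-invariants, so Theorem~\ref{T:twist} gives the bound $O(p^{64}R^{10})$.

\medskip\noindent{\em Case 2: $m$ is bounded.}
The field $\Q(E[m])$ has bounded degree and discriminant $(2R)^{O(1)}$. The number
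of fields of bounded degree and discriminant at most $Z$ is polynomial in $Z$
\cite{Sch}, so there are $(2R)^{O(1)}$ possibilities for $E[m]$ with its Weil
pairing. Each defines a twist of $X(m)$ over $\Q$, of bounded genus $g\ge3$. Its
Jacobian has good reduction outside $mR$, hence rank $r\ll\log 2R$
\cite[Proposition~5.1]{Rem}. By~\cite{DGH}, the twist has at most
$c(g)^{1+r}=(2R)^{O(1)}$ rational points.
\end{proof}

\subsection{From solutions to elliptic curves}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that two primitive solutions satisfy
$(Ax'^2,By'^3,Cz'^n)=\lambda(Ax^2,By^3,Cz^n)$. A prime dividing the numerator of
$\lambda$ would divide $x',y',z'$, and one dividing the denominator would divide
$x,y,z$. So $\lambda=\pm1$. Thus at most $8$ primitive solutions give the same
point $(By^3:Cz^n)\in\PP^1(\Q)$, and at most $24$ have $xyz=0$.

If $xyz\ne0$, we use the Frey curve of~\cite{PSS} with coefficients inserted:
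\[
 E\colon Y^2=X^3+3ABy\,X-2A^2Bx .
\]
It has $c_4=-144ABy$, discriminant $-1728A^3B^2Cz^n$, and
$j=1728\,By^3/(Cz^n)$. Let $q\nmid6mR$ be prime. If $q\nmid z$, then $E$ has good
reduction at $q$. If $q\mid z$, then $q\nmid y$, so the reduction is multiplicative
and the valuation of the discriminant is divisible by $m$. In both cases $E[m]$ is
unramified at $q$. Now apply Theorem~\ref{T:curves} with the radical of $6R$ in
place of $R$, and enlarge $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:most}]
If $C\ne1$, such a solution has $xy\ne0$. The fraction $j(E)/1728=y^3/(Cz^p)$ is in
lowest terms, so $j(E)$ determines $C$. All the modules $E[p]$ are unramified
outside $S\cup\{2,3,p\}$, so Theorem~\ref{T:curves} applies to all $C$ at once.
\end{proof}

For the rest of the paper, fix $\rho$ as in Theorem~\ref{T:twist} and put
$\Sigma=\Sigma(\rho)$. Equation~\eqref{E:main} will not appear again, and we
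reuse its letters.

\section{Eisenstein descent}\label{S:descent}

\subsection{An algebra of degree $p+1$}

Let $K$ be the \'etale $\Q$-algebra such that $\Hom(K,\Qbar)$ is $\PP^1(\F_p)$
with $\GQ$ acting through $\rho$. Its degree is $d=p+1$. A point of $J(K)$ is a
$\GQ$-equivariant map $\PP^1(\F_p)\to J(\Qbar)$, so each $x\in\Sigma$ gives
\[
 P(x):=(P_a(x))_a\in J(K).
\]
Let $D_K$ and $h_K$ be the products of the absolute discriminants and of the class
numbers of the fields composing $K$.

\begin{lemma}\label{L:class}
We have $D_K\le(p^4R)^d$ and $h_K^3\le(64p^8R^2)^d$.
\end{lemma}

\begin{proof}
At a prime above $q$ with ramification index $e$, the exponent of the different is
at most $e-1+e\,v_q(e)$, and $e$ divides $\#\PGL_2(\F_p)=p^3-p$. Hence
$v_q(D_K)\le d(1+v_q(p^3-p))$ for $q\mid pR$, which gives the first bound. By
Minkowski's theorem every ideal class contains an integral ideal of norm at most
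$D_K^{1/2}$. The number of these is at most $D_K^{2/3}\zeta_K(4/3)\le4^dD_K^{2/3}$.
\end{proof}

\subsection{An eigenspace of moderate dimension}

Let $\nu$ be the numerator of $(p-1)/12$, and let $I\subset\T$ be the Eisenstein
ideal. We use three results of Mazur~\cite[II.9.7, II.11, II.18.10]{Ma77}:
\begin{itemize}
\item $\T/I\isom\Z/\nu\Z$;
\item $J[I]$ contains $\GQ$-submodules isomorphic to $\Z/\nu\Z$ and to $\mu_\nu$;
\item $I$ is locally principal.
\end{itemize}

\begin{proposition}\label{P:rank}
There is a newform $f$ for which $r:=\dim e_f(J(K)\otimes\R)$ satisfies
\[
 r\le(1+o(1))\,p\left(16+\frac{2\log R}{\log p}\right).
\]
\end{proposition}

\begin{proof}
Choose $f$ with $r$ minimal. Then $J(K)\otimes\Q$ contains a free
$\T\otimes\Q$-module of rank $r$. Let $\ell^e>1$ be a prime power exactly dividing
$\nu$. The ring $\T_\ell=\T\otimes\Z_\ell$ is a product of local rings and $\T$ is
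dense in it, so $I\T_\ell=\eta\T_\ell$ for some $\eta\in\T$. Let
$M=J(K)\otimes\Z_\ell$. Passing to $M$ modulo torsion, we get
\begin{equation}\label{E:lower}
 \#(M/\eta M)\ge|\det(\eta\mid M\otimes\Q)|_\ell^{-1}
 \ge\#(\T_\ell/\eta\T_\ell)^r=\ell^{er}.
\end{equation}

The endomorphism $\eta$ is an isogeny. The $\ell$-part $U$ of its kernel is the
$\ell$-part of $J[I]$. It has order $\ell^{2e}$, because the rational Tate module
is free of rank $2$ over $\T_\ell\otimes\Q$. The submodules $\Z/\ell^e\Z$ and
$\mu_{\ell^e}$ of $U$ meet in at most $2$ elements. So $U$ has a filtration with at
most three quotients $U'$, each of the form $\Z/\ell^i\Z$ or $\mu_{\ell^i}$.

Write $\HH^1_S$ for the cohomology of the maximal extension unramified outside the
set $S$ of places above $p$, $\ell$ and $\infty$, summed over the factors of $K$.
Since $J$ has good reduction outside $p$, the Kummer map embeds $M/\eta M$ in
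$\HH^1_S(U)$. Let $h_\ell$ be the $\ell$-part of $h_K$. As $\#S\le3d$, Kummer theory
and the $S$-unit theorem give $\#\HH^1_S(\mu_{\ell^i})\le h_\ell\,\ell^{3di}$. Class
field theory gives
\[
 \#\HH^1_S(\Z/\ell^i\Z)\le h_\ell\prod_{v\mid p\ell}(\OO_v^\times:\OO_v^{\times\ell^i})
 \prod_{v\mid\infty}(K_v^\times:K_v^{\times\ell^i})\le h_\ell\,\ell^{4di}.
\]
In both cases $\#\HH^1_S(U')\le h_\ell(\#U')^{4d}$. Therefore
$\#(M/\eta M)\le h_\ell^3\,\ell^{8de}$. Combining this with \eqref{E:lower} and
multiplying over $\ell$ yields $\nu^r\le h_K^3\,\nu^{8d}$. Now use
Lemma~\ref{L:class} and $\log\nu=(1+o(1))\log p$.
\end{proof}

\section{Points of small height}

\begin{proposition}\label{P:small}
The number of $x\in\Sigma$ with $h(x)\le p^3$ is $O(p^{16}R)$.
\end{proposition}

\begin{proof}
By Minkowski's second theorem, applied to each factor, $K$ has a $\Q$-basis of
integers whose conjugates have absolute value at most $D_K^{1/2}$. A nonzero
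polynomial of degree at most $d^2$ cannot vanish on all of $\{0,\dots,d^2\}^d$. So
there is an integer $\beta\in K$ whose conjugates $\beta_a$ are nonzero, distinct,
and of absolute value at most $d^3D_K^{1/2}$. Put $w=\sum_a\beta_aj_a$. For
$x\in\Sigma$, the value $w(x)$ is a trace from $K$, so it is rational.

At each of the $D/p$ cusps of $X$, the function $j$ has a pole of order $p$, one
$j_a$ has a pole of order $p^2$, and the other $j_a$ have simple poles. Every $a$
is singled out by some cusp, so the $j_a$ are linearly independent. Since the
$\beta_a$ are distinct, $w$ has trivial stabilizer in $G$. Since they are nonzero,
$w$ has a pole of order $p^2$ at every cusp. Hence $(1:j:w)$ maps $X$ birationally
onto a plane curve of degree $\delta=pD\asymp p^4$.

From $\Phi_p(j,j_a)=0$ we get $|j_a|_v\le\max(1,|j|_v)^{p+1}$ at finite places, and
the same up to a factor $\exp(O(p\log p))$ at infinite places. So the points to be
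counted map to distinct rational points of multiplicative height at most $B$,
where $\log B\ll p^4+p\log R$. By~\cite[Theorem~2]{CCDN}, an integral plane curve
of degree $\delta$ over $\Q$ has $O(\delta^4B^{2/\delta})$ such points, and this is
$O(p^{16}R)$. If our curve is not defined over $\Q$, its rational points lie also
on a conjugate curve, so there are at most $\delta^2$ of them.
\end{proof}

\section{Heights attached to Hecke operators}

\subsection{Adelic line bundles}

We use adelically metrized line bundles~\cite{Zh95b}, written additively and with
rational coefficients. See~\cite{CL} for their curvature measures and the
Poincar\'e--Lelong formula at finite places. Give $\OO(1)$ on $\PP^1$ the metric in
which the section $1$ has norm $\max(1,|j|_v)^{-1}$. Its pullback $\ov H$ to $X$
has height function $h$.

Let $\ov\calB$ be the Poincar\'e bundle on $J\times J$ with its canonical metric,
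the sign being such that its restriction to the diagonal is ample. Its height
function is the N\'eron--Tate pairing $\langle\ ,\ \rangle$. It is symmetric and
biadditive as a metrized bundle, and at every place its restrictions to the
fibers of the two projections have curvature zero.

Throughout this section and the next, fix
\begin{equation}\label{E:t}
 t\in\T\otimes\Q\quad\text{with $t_f>0$ for all $f$ and }\sum_ft_f=1 .
\end{equation}
Eventually $t$ will approximate an idempotent $e_f$, so it matters that no implied
constant depends on $t$. Let $\ov\calB_t=(1\times t)^*\ov\calB$, and let $\ov L_t$
be its restriction to the diagonal. Then $L_t$ is ample and symmetric, $\ov L_t$
is semipositive, and $\deg\iota^*L_t=2\sum t_f=2$. For tuples $P=(P_a)$ and
$P'=(P'_a)$ of points of $J(\Qbar)$, put
\[
 (P,P')_t=\sum_a\langle P_a,tP'_a\rangle,\qquad |P|_t^2=(P,P)_t .
\]
The bundle $\ov\Theta=\sum_aP_a^*\ov L_t$ on $X$ has height function
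$x\mapsto|P(x)|_t^2$.

\subsection{Comparison with the height of $j$}

\begin{proposition}\label{P:compare}
There is an isomorphism $\Theta\isom2H$ under which the two metrics at a place
above $v$ differ by a factor $e^{\psi_v}$, where $\psi_v=0$ for $v\ne p,\infty$,
and $|\psi_p|,|\psi_\infty|\ll p\log p$. In particular,
\begin{equation}\label{E:compare}
 |P(x)|_t^2=2h(x)+O(p\log p)\qquad\text{for all }x\in X(\Qbar).
\end{equation}
\end{proposition}

\begin{proof}
The bundle $\ov\Theta$ is the pullback to $X$ of the norm of $\iota^*\ov L_t$ under
$j\colon X_0(p)\to\PP^1$. Over $\Z[1/p]$ this map is finite and flat, and $J$ is an
abelian scheme. So away from $p$ and $\infty$, the metrics on the norm come from a
$\Q$-line bundle of degree $2$ on $\PP^1_{\Z[1/p]}$, which must be $\OO(2)$. This
gives an isomorphism with $\psi_v=0$ for $v\ne p,\infty$. We view $\psi_p$ and
$\psi_\infty$ as functions on the $j$-line. Cusps map to torsion points of $J$, so
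both heights vanish at $j=\infty$, and $\psi_p(\infty)+\psi_\infty(\infty)=0$. After
scaling the isomorphism by a rational power of $p$, both terms are $O(1)$.

For $v\in\{p,\infty\}$, the curvature of $\iota^*\ov L_t$ is $2\mu_v$ for a
probability measure $\mu_v$. The curvature of the norm is its direct image, and
determines the metric up to a constant. Thus $\psi_v$ differs by a constant from
$\pm2U_v$, where
\[
 U_v(w)=\int\log|j-w|_v\,d\mu_v-\log^+|w|_v .
\]
It remains to show that $U_v\ll p\log p$.

\medskip\noindent{\em Case 1: $v=p$.}
Since $\ov L_1-\ov L_t$ is semipositive, $2\mu_p$ is dominated by the curvature of
$\iota^*\ov L_1$. That is a multiple of Zhang's admissible
measure~\cite{Zh93}, so $\mu_p$ is supported on the skeleton of any semistable
model. The model of~\cite[VI.6]{DR} has two components in its special fiber. The
function $j$ is nonconstant on both, and is an isomorphism on one. They cross at
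the supersingular points, with local equations $\xi\xi'=p^e$, where $e\le3$. On the
annulus $|p|^e<|\xi|<1$, the function $j$ is therefore a Laurent series in $\xi$
bounded by $1$, and after possibly exchanging $\xi$ and $\xi'$, the coefficient of
$\xi$ is a unit. So on the whole skeleton we have $|j|\le1$ and $|j-w|\ge|p|^3$ for
every $w\in\C_p$. Hence $-3\log p\le U_p\le0$.

\medskip\noindent{\em Case 2: $v=\infty$.}
Write $\tau=x+iy$ on the upper half plane, and scale each newform so that
$|f|^2dx\,dy$ has mass $1$ on $X_0(p)$. Then $\mu_\infty=\sum t_f|f|^2dx\,dy$, so it
suffices to treat one measure $|f|^2dx\,dy$. Its direct image $\mu$ on the standard
fundamental domain $\calF$ of $\SL_2(\Z)$ has a density that is a sum of $p+1$
terms $|\varphi|^2$, where
\[
 \varphi=f|_2\gamma=\sum_{n\ge1}b_ne^{2\pi in\tau/p},\qquad\gamma\in\SL_2(\Z).
\]
The region $0\le x\le p$, $y\ge1/2$ is covered by $O(p)$ translates of $\calF$, so
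the integral of $|\varphi|^2$ over it is $O(p)$. By Parseval's formula,
$|b_n|\ll(n/p)^{1/2}e^{\pi n/p}$. On $\calF$ we have $2\pi(y-\frac12)\ge y+1$, so
\[
 |\varphi|\ll e^{-y/p}\sum_n(n/p)^{1/2}e^{-n/p}\ll p\,e^{-y/p}.
\]
Thus the probability measure $\mu$ has density $O(p^3e^{-2y/p})$. Splitting the
integral at $y=3p\log p$, we find
\[
 \int\log^+|j|\,d\mu\ll\int y\,d\mu\ll p\log p .
\]
The function $j$ has ramification indices at most $3$, and its derivative tends to
infinity with $y$. So for $\epsilon\le1$ the set of $\tau\in\calF$ with
$|j(\tau)-w|<\epsilon$ has area $O(\epsilon^{2/3})$, uniformly in $w$. Hence
\[
 \int\log^+\frac1{|j-w|}\,d\mu\ll\int_0^\infty\min(1,p^3e^{-2u/3})\,du\ll\log p .
\]
Finally, $\bigl|\log|j-w|-\log^+|w|\bigr|\le\log^+|j|+\log^+(1/|j-w|)+\log2$.
\end{proof}

\section{Vojta's method with Hecke weights}

\subsection{The divisor}

Let $Y=X\times X$, a surface over $\Q(\zeta)$. Subscripts $1$ and $2$ denote pullback
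from the two factors. Fix $s\in\Q$ with $|s|\ge1$, and $\alpha\in\Q$ with
$2.01\le\alpha\sqrt p\le2.02$. Define
\[
 \ov A=s^2\ov H_1+\ov H_2,\qquad
 \ov\calP=\sum_a(P_a\times P_a)^*\ov\calB_t,\qquad
 \ov V=\alpha\ov A-2s\ov\calP .
\]
Then
\begin{equation}\label{E:hV}
 h_{\ov V}(x_1,x_2)=\alpha\bigl(s^2h(x_1)+h(x_2)\bigr)-2s\,(P(x_1),P(x_2))_t .
\end{equation}

\begin{lemma}\label{L:intersection}
We have $A^2=2s^2D^2$, $A\cdot\calP=0$ and $-2D^2/p\le\calP^2\le0$. Consequently
$V\cdot A>0$ and $V^2\gg s^2D^2/p$.
\end{lemma}

\begin{proof}
The first two formulas hold because $H$ has degree $D$, while $\calP$ has degree $0$
on the fibers of both projections. The endomorphism of $\Jac X$ belonging to $\calP$
is, up to sign, the symmetric endomorphism $T=\sum_a\pi_a^*\,t\,\pi_{a*}$. So
$\calP^2=-\Tr(T^2)$, the trace being taken on $\HH^1$.

Put $m_{ab}=\pi_{a*}\pi_b^*$. Then $m_{aa}=D/(p+1)$, and by $2$-transitivity all
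$m_{ab}$ with $a\ne b$ are equal. The image of $\sum_b\pi_b^*$ is fixed by $G$, and
$X/G$ has genus $0$, so $\sum_b\pi_b^*=0$. Hence $m_{ab}=-D/(p(p+1))$ for $a\ne b$, and
\[
 \Tr(T^2)=\Bigl(\sum_{a,b}m_{ab}^2\Bigr)\cdot2\sum_ft_f^2
 =\frac{2D^2}p\sum_ft_f^2\le\frac{2D^2}p .
\]
It follows that $V^2\ge2s^2D^2(\alpha^2-4/p)$.
\end{proof}

\subsection{A small section}

For a nonzero section $u$ of an adelic line bundle on $Y$ and a place $v$ of $\Q$,
let $\|u\|_v$ be the supremum of its norm over all points and all places above $v$.
Put $h(u)=\sum_v\log\|u\|_v$.

\begin{lemma}\label{L:siegel}
For every sufficiently large and divisible $n$, there is a nonzero section $u$ of
$n\ov V$ with $h(u)\le O(ns^2p^2\log p)$.
\end{lemma}

\begin{proof}
Put $\ov N=\ov A+s^2\ov\Theta_1+\ov\Theta_2-2s\ov\calP$ and $\ov W=(3-\alpha)\ov A$.
By Proposition~\ref{P:compare}, $N-W\isom V$, and passing from the metric of
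$n(\ov N-\ov W)$ to that of $n\ov V$ changes $h(u)$ by $O(ns^2p\log p)$. So we may
work with $\ov N-\ov W$.

Write $s=s_1/s_2$ with integers $s_1,s_2$. By biadditivity, $s_2^2(\ov N-\ov A)$ is
the sum of the pullbacks of $\ov L_t$ under the maps
$(x_1,x_2)\mapsto s_1P_a(x_1)-s_2P_a(x_2)$. Thus $N$ is ample, $\ov N$ is
semipositive, and
\[
 h_{\ov N}(x_1,x_2)=s^2h(x_1)+h(x_2)+|sP(x_1)-P(x_2)|_t^2\ge0 .
\]
For an adelic line bundle $\ov M$, let $\Gamma(\ov M)$ be the $\Z$-lattice of sections
with $\|u\|_v\le1$ for all finite $v$, normed by $\|\ \|_\infty$. We need two facts.
\begin{enumerate}
\item[(i)] For $n$ large and divisible, $\Gamma(n\ov N)$ contains a $\Q$-basis of
$\HH^0(Y,nN)$ whose elements have norm at most $e^n$. By Zhang's arithmetic
Nakai--Moishezon theorem, this holds for every ample bundle with a semipositive
adelic metric and nonnegative height function; see~\cite{Zh95a,Zh95b} and
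\cite[Theorem~1.2]{Ba}.
\item[(ii)] Nonzero elements of $\Gamma(n\ov N+n\ov W)$ have norm at least
$e^{-n\kappa}$, where $1\le\kappa\ll s^2p\log p$. Indeed, the points at which $j_1$
and $j_2$ are roots of unity are Zariski dense, and by \eqref{E:compare} their
height for $\ov N+\ov W$ is $O(s^2p\log p)$. Apply the product formula at one of
them where the section does not vanish.
\end{enumerate}
Here and below, $j_1$ and $j_2$ denote the function $j$ on the two factors of $Y$.

Write $nW=n_1H_1+n_2H_2$, and let $w_1,\dots,w_4$ be its sections $1$, $j_1^{n_1}$,
$j_2^{n_2}$, $j_1^{n_1}j_2^{n_2}$. At every point and place, the largest of their
norms is $1$. Consider the map
\[
 \Gamma(n\ov N)^4\longrightarrow\Gamma(n\ov N+n\ov W)^6,\qquad
 (u_i)_i\longmapsto(w_iu_k-w_ku_i)_{i<k}.
\]
Its kernel consists of the tuples $(w_iu)_i$ with $u\in\Gamma(n\ov N-n\ov W)$, and
$\|u\|_\infty=\max_i\|w_iu\|_\infty$. Let $a$ and $b$ be the ranks of the source and
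the kernel. Since $N^2\le18s^2D^2$, Riemann--Roch and Lemma~\ref{L:intersection} give
$a/b\le5N^2/V^2\ll p$ for large $n$.

Let $Z=5ae^{n+n\kappa}$ and $M=\lceil Z^{a/b}\rceil$. From (i) we get $a$ independent
vectors of norm at most $e^n$ in the source. Their $M^a$ combinations with
coefficients in $\{0,\dots,M-1\}$ have images of norm at most $2aMe^n$ in a lattice
of rank $a-b$. By (ii) and a comparison of volumes, there are at most
$(MZ)^{a-b}<M^a$ different images. The difference of two combinations with the same
image gives $u\ne0$ with $h(u)\le\log(aMe^n)$. This is $O(pn\kappa)$ for large $n$,
since $a$ grows only quadratically with $n$.
\end{proof}

\subsection{The norm polynomial}

The map $\sum_{g\in G}P_a\circ g$ from $X$ to $J$ factors through $\PP^1$, so it is
constant. Evaluating it at a cusp shows that its value is torsion. By biadditivity,
the sum of the $G\times G$-translates of $\ov\calP$ is trivial as an adelic $\Q$-line
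bundle. So for $n$ sufficiently divisible, the product of the $D^2$ translates of
$u$ is a section of $n\alpha D^2\ov A$. Doubling $n$ and squaring $u$ is never
needed for invariance, since $G\times G$ acts on this section by a character and
has no nontrivial characters. The product is therefore a nonzero polynomial
$F_s(j_1,j_2)$ over $\Q(\zeta)$, of degrees at most
\[
 d_1=n\alpha D^2s^2,\qquad d_2=n\alpha D^2 .
\]
At every place, the coefficients of a polynomial are bounded by its supremum on
$|j_1|=|j_2|=1$. So the projective height of $F_s$ satisfies
\begin{equation}\label{E:hF}
 h(F_s)\le D^2h(u)\le O(d_1p^{5/2}\log p).
\end{equation}

Let $x_1,x_2\in\Sigma$. These are not CM points, so $j_1-j(x_1)$ and $j_2-j(x_2)$ are
local coordinates on $Y$ at $(x_1,x_2)$. The {\em index} of a section at this point is
the least value of $i_1/d_1+i_2/d_2$ over the exponents $(i_1,i_2)$ occurring in its
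Taylor series. It is additive in products, so $\ind u\le\ind F_s$.

\subsection{Discs of convergence}

\begin{lemma}\label{L:disc}
Let $x\in\Sigma$ and $\xi=j(x)$. There are numbers $r_v(x)\in(0,1]$, indexed by the
places of $\Q$ and almost all equal to $1$, such that
$\sum_v\log(1/r_v(x))\ll p^3(1+h(x))$, and such that at each place above $v$, the map
$j\colon X\to\PP^1$ has an analytic section through $x$ over the disc
$|j-\xi|_v<r_v(x)$.
\end{lemma}

\begin{proof}
Let $\Delta\in\Z[j]$ be the discriminant of $\Phi_p$ in its second variable. It has
degree at most $2p(p+1)$ and coefficients of size $\exp(O(p^2\log p))$. Since $\xi$ is
not a CM value, $\Delta(\xi)\ne0$. Over the locus $\Delta\ne0$ of the affine line,
$X$ is a connected component of the scheme of orderings of the roots of $\Phi_p$. So
it suffices to find a disc on which $\Delta\ne0$ and all the roots are analytic. Put
\[
 M_v=\max(1,|\xi|_v),\qquad
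 r_v(x)=\bigl(\epsilon_v\,|\Delta(\xi)|_v\,M_v^{-p(p+1)^2}\bigr)^2 .
\]
Here $\epsilon_v=1$ for finite $v$, and $\epsilon_\infty=\exp(-c_1p^2\log p)$ for a
large absolute constant $c_1$. The bound for the sum follows from the product
formula.

At $v=\infty$, the bounds for $\Delta$ show that $r_v(x)\le1$ and that $\Delta$ has
no zero on the disc. The disc is simply connected, so the roots are analytic. At a
finite $v$, divide the roots by a constant of absolute value $M_v^{p+1}$. They then
satisfy a monic equation whose coefficients are $v$-integral polynomials in
$j-\xi$, and whose discriminant at $j=\xi$ has absolute value $r_v(x)^{1/2}$. Hensel's
lemma, in the ring of analytic functions on any closed disc of radius less than
$r_v(x)$, finishes the proof.
\end{proof}

\subsection{The height inequality}

\begin{proposition}\label{P:vojta}
Let $x_1,x_2\in\Sigma$ have height at least $p^3$. If $F_s$ has index at most
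$p^{-10}$ at $(j(x_1),j(x_2))$, then
\[
 2s\,(P(x_1),P(x_2))_t\le(1+o(1))\,\alpha\bigl(s^2h(x_1)+h(x_2)\bigr).
\]
\end{proposition}

\begin{proof}
Among the exponents realizing the index of $u$, let $(i_1,i_2)$ be the one with
least $i_1$. Its Taylor coefficient is a nonzero algebraic element $\gamma$ of the
fiber of $nV$ at $(x_1,x_2)$, independent of the choice of local trivialization. We
claim that at each place above $v$,
\begin{equation}\label{E:cauchy}
 \log\|\gamma\|\le\log\|u\|_v-i_1\log r_v(x_1)-i_2\log r_v(x_2)+c_v,
\end{equation}
where $c_\infty=n\alpha(s^2+1)\log2$, and $c_v=0$ for finite $v$.

By Lemma~\ref{L:disc}, we may work on a closed polydisc around $(x_1,x_2)$ with any
radii $r_1<r_v(x_1)$ and $r_2<r_v(x_2)$ in the value group. Trivialize $n\alpha A$
there by the section $1$, the logarithm of whose norm differs from its central value
by at most $c_v$. Trivialize $-2ns\calP$ by any analytic section $\sigma$. Then $u$
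becomes an analytic function $\varphi$; let $\varphi_0$ be its coefficient of exponent
$(i_1,i_2)$. Since $\ov\calP$ has curvature zero on the fibers of both projections,
$\log\|\sigma\|$ is harmonic in each variable separately.

If $v$ is finite, harmonic functions on an open disc are constant. So $\|\sigma\|$ is
constant on the open polydisc, and \eqref{E:cauchy} follows from Cauchy's inequality
by letting $r_k$ tend to $r_v(x_k)$.

If $v=\infty$, the mean of $\log\|\sigma\|$ over the torus of radii $(r_1,r_2)$ is its
central value. So it suffices to show that the mean of $\log|\varphi|$ is at least
$\log(|\varphi_0|r_1^{i_1}r_2^{i_2})$. By our choice of $(i_1,i_2)$, there are positive
integers $k_1,k_2$ such that it is the only exponent of $\varphi$ minimizing
$k_1i_1+k_2i_2$. For $(z_1,z_2)$ on the torus, the function
$z\mapsto\varphi(z^{k_1}z_1,z^{k_2}z_2)$ on the unit disc has leading coefficient
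$\varphi_0z_1^{i_1}z_2^{i_2}$. Apply Jensen's inequality to it and average over
$(z_1,z_2)$. This proves \eqref{E:cauchy}.

Summing \eqref{E:cauchy} over all places with the usual weights, and using Lemmas
\ref{L:siegel} and~\ref{L:disc}, we obtain
\[
 -n\,h_{\ov V}(x_1,x_2)\le O\bigl(ns^2p^2\log p+p^3i_1h(x_1)+p^3i_2h(x_2)\bigr).
\]
Put $Q=n\alpha(s^2h(x_1)+h(x_2))$. As $h(x_1)\ge p^3$, the first term on the right is
$O(Qp^{-1/2}\log p)$. As $i_k\le p^{-10}d_k$ and $D^2\le p^6$, the other two are
$O(Q/p)$. Now use \eqref{E:hV}.
\end{proof}

\section{Points of large height}\label{S:large}

\subsection{Bounds for the index}

For points of comparable height, the following averaged bound takes the place of
Mumford's gap principle.

\begin{lemma}\label{L:grid}
Let $F\ne0$ be a polynomial over $\Qbar$ of degrees at most $d_1,d_2$, and let
$Z_1,Z_2\subset\Qbar$ be finite. The sum of the indices of $F$ at the points of
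$Z_1\times Z_2$ is at most $\#Z_1+\#Z_2$.
\end{lemma}

\begin{proof}
For $\xi\in Z_1$, let $(j_1-\xi)^{i(\xi)}$ exactly divide $F$. Let $i(\xi,\xi')$ be
the order at $j_2=\xi'$ of the restriction of the quotient to $j_1=\xi$. The index at
$(\xi,\xi')$ is at most $i(\xi)/d_1+i(\xi,\xi')/d_2$. Now use $\sum_\xi i(\xi)\le d_1$
and $\sum_{\xi'}i(\xi,\xi')\le d_2$.
\end{proof}

For points of very different heights we use Roth's lemma
\cite[Lemma~6.3.7]{BG}.

\begin{lemma}\label{L:roth}
Let $F$ be as in Lemma~\ref{L:grid}, let $\xi_1,\xi_2\in\Qbar$, and let
$0<\sigma\le1/2$. Suppose that $d_2/d_1\le\sigma$, and that
$d_kh(\xi_k)\ge\sigma^{-1}(h(F)+8d_1)$ for $k=1,2$. Then the index of $F$ at
$(\xi_1,\xi_2)$ is at most $4\sqrt\sigma$.
\end{lemma}

\subsection{Nearly orthogonal subsets}

Let $f$ and $r$ be as in Proposition~\ref{P:rank}. The pairing $(\ ,\ )_t$ extends by
linearity to $t=e_f$, and makes $e_f(J(K)\otimes\R)$ a Euclidean space of dimension
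$r$. Since $e_f$ is a limit of elements satisfying \eqref{E:t}, the estimate
\eqref{E:compare} holds for it too. So $e_fP(x)\ne0$ when $h(x)\ge p^3$; let $v(x)$ be
the unit vector in its direction. Put $\theta=1.02/\sqrt p$, and call two distinct
points {\em close} if $|v(x_1)\cdot v(x_2)|>\theta$.

Let $\lambda=1.01$, and let $i_0\ll\log p$ be the least integer with
$\lambda^{2i_0}\ge p^{21}$. Say that $x\in\Sigma$ has {\em level} $i\ge0$ if
$\lambda^{2i}p^3\le h(x)<\lambda^{2i+2}p^3$.

\begin{proposition}\label{P:close}
Let $\Omega\subset\Sigma$ be a finite set whose points either all have level less
than $i_0$, or all have level at least $i_0$. Then $\Omega$ has a subset of size
$\gg\#\Omega/(p^{10}\log p)$ containing no close pair.
\end{proposition}

\begin{proof}
Choose $t$ as in \eqref{E:t}, so near to $e_f$ that every close pair in $\Omega$
satisfies
\begin{equation}\label{E:close}
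 |(P(x_1),P(x_2))_t|>\theta\,|P(x_1)|_t\,|P(x_2)|_t .
\end{equation}
Let $\Omega_i$ be the set of points of level $i$ in $\Omega$. Fix $i\le l$ and put
$s=\lambda^{l-i}$. For $x_1\in\Omega_i$ and $x_2\in\Omega_l$, the ratio
$s\sqrt{h(x_1)/h(x_2)}$ lies between $\lambda^{-1}$ and $\lambda$. Suppose that $F_s$
and $F_{-s}$ both have index at most $p^{-10}$ at $(j(x_1),j(x_2))$. Then
Proposition~\ref{P:vojta} and \eqref{E:compare} give
\[
 \frac{|(P(x_1),P(x_2))_t|}{|P(x_1)|_t\,|P(x_2)|_t}
 \le(1+o(1))\cdot\frac\alpha2\cdot\frac{\lambda+\lambda^{-1}}2<\theta .
\]
So by \eqref{E:close}, at each close pair one of $F_{\pm s}$ has index greater than
$p^{-10}$. The points of $\Sigma$ have distinct $j$-invariants, so by
Lemma~\ref{L:grid} there are at most $2p^{10}(\#\Omega_i+\#\Omega_l)$ close pairs in
$\Omega_i\times\Omega_l$.

If $i\ge i_0$ and $l-i\ge i_0$, there are none. Indeed, in this case
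$d_2/d_1=s^{-2}\le p^{-21}$, and both $d_1h(x_1)$ and $d_2h(x_2)$ are at least
$d_1\lambda^{2i}p^3\ge d_1p^{24}$. By \eqref{E:hF}, Lemma~\ref{L:roth} applies with
$\sigma=p^{-21}$, and both indices are at most $4p^{-21/2}\le p^{-10}$.

Under either hypothesis on $\Omega$, then, close points have levels differing by less
than $i_0$. So $\Omega$ contains $O(i_0p^{10}\#\Omega)$ close pairs. By Tur\'an's
theorem, a graph with $N$ vertices and average degree $\delta$ has an independent set
of size at least $N/(1+\delta)$.
\end{proof}

The last ingredient is the tensor power bound of Welch~\cite{We}; see also~\cite{Al}.

\begin{lemma}\label{L:code}
Let $k\ge\max(14,3r/p)$ be an integer. If $v_1,\dots,v_N\in\R^r$ are unit vectors with
$|v_i\cdot v_l|\le\theta$ for $i\ne l$, then $N\le p^k$.
\end{lemma}

\begin{proof}
The symmetric matrix with entries $(v_i\cdot v_l)^k$ has trace $N$ and rank at most
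$b=\binom{r+k-1}k$. The trace of its square is at most $N+N^2\theta^{2k}$. The
Cauchy--Schwarz inequality for its eigenvalues gives $N\le b(1+N\theta^{2k})$. Moreover
\[
 b\,\theta^{2k}\le\Bigl(\frac{e(r+k)\theta^2}k\Bigr)^k
 \le\Bigl(1.0404\,e\Bigl(\frac13+\frac1p\Bigr)\Bigr)^k\le0.95^k\le\frac12 .
\]
Hence $N\le2b\le\theta^{-2k}\le p^k$.
\end{proof}

\subsection{Conclusion of the proof}

By Proposition~\ref{P:rank}, we may take $k=\lceil48.5+7\log R/\log p\rceil$ in
Lemma~\ref{L:code}. So a set of points of height at least $p^3$ without close pairs has
at most $p^{49.5}R^7$ elements. By Proposition~\ref{P:close}, applied to each of the two
ranges of levels, every finite set of points of $\Sigma$ of height at least $p^3$ has
$O(p^{59.5}R^7\log p)$ elements. Adding the points counted in
Proposition~\ref{P:small}, we get $\#\Sigma\le p^{60}R^7$ for $p>p_0$. This proves
Theorem~\ref{T:twist}, and with it Theorems \ref{T:main} and~\ref{T:curves}.

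\end{document}
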